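\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\sC}{\mathsf C}
\newcommand{\sW}{\mathsf W}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\dbar}{\bar\partial}
\newcommand{\git}{/\!\!/}
\newcommand{\IP}[1]{\langle#1\rangle}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\re}{Re}

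\begin{document}

\title{The conformal limit of an arbitrary polystable Higgs bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A polystable $G$-Higgs bundle on a compact Riemann surface, with $G$ complex reductive, determines flat connections $\nabla_{R,\hbar}$ depending on $R>0$ and $\hbar\in\C^\times$. We show that these always converge as $R\to0$, with no hypothesis on the limit of the Higgs bundle under scaling. The resulting conformal limit is a bijection from the Dolbeault to the de Rham moduli space. The connections have a convergent expansion in fractional powers of $R$. In rank $N$ the error is $O(R^{2/N})$, and this exponent is optimal.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Summary}

We prove that the conformal limit introduced by Gaiotto \cite{Gai} exists for every polystable Higgs bundle on a compact Riemann surface, and that it is a bijection onto the completely reducible flat connections. For vector bundles this is Theorem \ref{thm:main}, which also gives the exact rate of convergence. For reductive structure groups it is Theorem \ref{thm:G}.

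\subsection{The case of $G=GL(N,\C)$}

Let $C$ be a compact Riemann surface of genus at least $2$, and let $(E,\dbar_E,\varphi)$ be a polystable Higgs bundle on $C$ of rank $N$ and degree zero. For $R>0$ let $h(R)$ be a harmonic metric for $(E,\dbar_E,R\varphi)$, with Chern connection $D_{h(R)}$. For each $\hbar\in\C^\times$ the connection
\begin{equation}\label{eq:family}
\nabla_{R,\hbar}=\hbar^{-1}\varphi+D_{h(R)}+\hbar R^2\varphi^{\dagger_{h(R)}}
\end{equation}
is flat. Its limit as $R\to0$, if there is one, is the \emph{conformal limit}. The known existence results impose conditions on the point $p=\lim_{R\to0}[(E,\dbar_E,R\varphi)]$ of the moduli space.
\begin{itemize}
\item Dumitrescu, Fredrickson, Kydonakis, Mazzeo, Mulase and Neitzke \cite{DFKMMN} treated the Hitchin component, where $p$ is the uniformizing Higgs bundle. They proved Gaiotto's conjecture that the limit is an oper.
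\item Collier and Wentworth \cite{CW} proved existence whenever $p$ is stable. They showed that the limit then identifies, biholomorphically, the Higgs bundles and the flat bundles which flow to $p$.
\item Kwong \cite{Kwong} allowed $p$ to be strictly polystable, provided that it has zero Higgs field or abelian automorphism group. His theorem covers the stable Higgs bundles in a subset, the central locus, of those which flow to $p$.
\end{itemize}

Here all conditions on $p$ are removed, and we obtain the following.
\begin{itemize}
\item The connections \eqref{eq:family} converge in $C^\infty$, without any change of gauge, to a partial oper given by an explicit formula.
\item They are analytic in a fractional power of $R$, and the error has exact order $R^{2a}$ for an explicitly described rational number $a\ge1/N$. The value $1/N$ occurs for every $N\geq 2$ and every $C$ (Example \ref{ex:sharp}).
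\item The conformal limit is a tensor equivalence between polystable Higgs bundles and completely reducible flat bundles. For every $p$, singular or not, it is an isomorphism between the two varieties of points which flow to $p$ (Proposition \ref{prop:attract}).
\end{itemize}
The bijection of moduli spaces is therefore regular on each of these varieties, although it is not globally continuous \cite{CW}.

\subsection{The method}

The proofs in \cite{DFKMMN,CW} apply the implicit function theorem at $p$. If $p$ has non-scalar automorphisms, the linearized equation has a kernel, and the harmonic metric can escape to infinity along the automorphism group at several different speeds. We show that after substituting $R=\tau^n$ and rescaling suitably, the metric becomes a real analytic function of a \emph{complex} variable $\tau$, including at $\tau=0$, and is equivariant under rotations of $\tau$. The equivariance eliminates every term of \eqref{eq:family} that could diverge. The main new ingredient is Proposition \ref{prop:finite}, which supplies this analyticity.

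Several ideas are borrowed. The gauge condition $D's=0$ comes from the deformation theory of Goldman--Millson and Simpson \cite{GM,S94,S97}. Its use in this problem, and the form of the limit, are due to \cite{CW} for stable $p$. Reduction to a finite-dimensional moment map near a polystable point is a familiar technique; see \cite{Fan,Kwong} for Higgs bundles. The induction on stabilizers in Proposition \ref{prop:finite} is modelled on Kirwan's partial desingularization \cite{Kir}, and resembles the iterated filtrations of \cite{HKKP}.

\subsection{The case of general $G$}

Because the conformal limit respects tensor products, the existence and bijectivity statements pass to all connected complex reductive groups. The proofs also work over a smooth projective variety of any dimension. Both extensions are in \S\ref{sec:G}.

\subsection{Punctures}

We do not treat Higgs fields with poles, which were the main concern of \cite{Gai}. For the parabolic case see \cite{CFW}.

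\section{Background, for $G=GL(N,\C)$}

\subsection{Higgs bundles and $\lambda$-connections}

Fix a K\"ahler form on $C$, with contraction operator $\Lambda$. For $\lambda\in\C$, a \emph{$\lambda$-connection} in a smooth vector bundle $E$ is an operator $\cD:\Omega^0(E)\to\Omega^1(E)$ with
\[
\cD(fe)=(\dbar f+\lambda\,\partial f)\,e+f\,\cD e .
\]
It is \emph{flat} if $\cD^2=0$. A flat $0$-connection is a Higgs bundle, $\cD=\dbar_E+\varphi$. For $\lambda\ne0$, a flat $\lambda$-connection is the same as the flat connection $\cD^{0,1}+\lambda^{-1}\cD^{1,0}$. Gauge transformations act by $g\cdot\cD=g\cD g^{-1}$.

Let $\sC_0$ be the category of semistable Higgs bundles of degree zero. For $\lambda\neq0$ let $\sC_\lambda$ be the category of flat $\lambda$-connections. These categories are abelian. The simple objects of $\sC_0$ are the stable Higgs bundles, and the semisimple ones are the polystable Higgs bundles.

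\begin{thm}[{\cite[Theorem 2.5]{S10}, \cite[Theorem 5.5]{Langer}}]\label{thm:filtration}
Every object $(E,\cD)$ of $\sC_\lambda$ has a finite decreasing filtration $F^\bullet$ by holomorphic subbundles such that $\cD^{1,0}F^j\subset F^{j-1}\otimes K_C$ and the associated graded Higgs bundle is semistable.
\end{thm}

We call $F^\bullet$ a \emph{Simpson filtration}. A flat bundle equipped with one is a \emph{partial oper}.

\subsection{Harmonic metrics}

Given a Hermitian metric $h$ and a $0$-connection $\cD=\dbar_E+\varphi$, flat or not, write $D_h=\dbar_E+\partial_E^h$ and put
\[
\cD^h=\partial_E^h+\varphi^{\dagger_h},\qquad
\mu(\cD)=i\Lambda[\cD^h,\cD]=i\Lambda\big(F_{D_h}+[\varphi,\varphi^{\dagger_h}]\big).
\]
For $x\in\Omega^1(\End E)$ set $x^\star=(x^{1,0})^\dagger-(x^{0,1})^\dagger$. With $g^*h=h(g\,\cdot,g\,\cdot)$ we have
\begin{equation}\label{eq:partner}
(\cD+x)^h=\cD^h+x^\star,\qquad
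(g\cdot\cD)^h=(g^\dagger)^{-1}\cD^hg^\dagger,\qquad
\cD^{g^*h}=g^{-1}(g\cdot\cD)^hg .
\end{equation}
The metric is \emph{harmonic} for a Higgs bundle $\cD$ if $\mu(\cD)=0$. By Hitchin and Simpson \cite{Hit,S88}, a Higgs bundle of degree zero has a harmonic metric exactly when it is polystable. Two harmonic metrics differ by an automorphism and give the same operator $\cD^h$. In particular, for polystable $\cD$ the operator
\begin{equation}\label{eq:DR}
D'(R)=\partial_E^{h(R)}+R^2\varphi^{\dagger_{h(R)}}
\end{equation}
is well defined. The connection \eqref{eq:family} corresponds to the $\hbar$-connection $\cD+\hbar D'(R)$.

Now let $D''=\dbar_0+\varphi_0$ be a polystable Higgs bundle of degree zero with harmonic metric $h_0$, and write $D'=(D'')^{h_0}=\partial_0+\varphi_0^\dagger$. Then $(D')^2=[D',D'']=0$, and
\[
(D'')^*=-i[\Lambda,D'],\qquad (D')^*=i[\Lambda,D''].
\]
Sums, duals and tensor products of such bundles are of the same kind, with the induced $D'$. We use two standard consequences of these identities \cite[\S\S1--2]{S92}.

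\begin{lem}\label{lem:hodge}
\textup{(a)} For a section $f$, the conditions $D''f=0$, $D'f=0$ and $D''D'f=0$ are equivalent.
\textup{(b)} A form which is $D'$-exact and $D''$-closed lies in the image of $D'D''$.
\end{lem}

Thus the finite-dimensional algebra $A$ of endomorphisms of $(E,D'')$ commutes with $D'$ and is closed under $\dagger$.

\subsection{Donaldson's functional}

Fix $h$, and use the $L^2$ inner product. For self-adjoint $u$, the K\"ahler identities give
\begin{equation}\label{eq:moment}
\frac{d}{dt}\Big|_{t=0}\IP{\mu(\cD+tx),u}=-2\re\IP{x,\cD u}.
\end{equation}
So $\mu$ is a moment map on the affine space of all $0$-connections, and it can be integrated to Donaldson's functional $M(\cD,g)$; see \cite[\S5]{S88}. This real function depends on the gauge transformation $g$ only through $g^*h$, and is characterized by
\begin{equation}\label{eq:donaldson}
M(\cD,1)=0,\qquad \frac{d}{dt}M(\cD,g_t)=2\re\IP{\mu(g_t\cdot\cD),\dot g_tg_t^{-1}}.
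\end{equation}
It satisfies $M(\cD,g_2g_1)=M(\cD,g_1)+M(g_1\cdot\cD,g_2)$.

\subsection{Gradings and normal pairs}

A \emph{grading} of $D''=\dbar_0+\varphi_0$ is an endomorphism $\xi$ of $E$ with constant rational eigenvalues, self-adjoint for some harmonic metric, such that
\[
\dbar_0\xi=0,\qquad[\xi,\varphi_0]=-\varphi_0 .
\]
A form of type $(j,k)$ with values in the $w$-eigenspace of $\ad\xi$ on $\End E$ is given the \emph{weight} $w+j$. We use the same convention on $\Hom(E_1,E_2)$ when both bundles are graded. We write $\sW$ for the operator which multiplies a form by its weight, and $s_m$ for the weight $m$ component of $s$. Only finitely many weights occur, and weights add under products. The operator $D''$ preserves weights, while $D'$ raises them by $1$.

\begin{defn}
A \emph{normal pair} on $E$ consists of a polystable Higgs structure $D''$ of degree zero and a form $s\in\Omega^1(\End E)$ such that
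\begin{equation}\label{eq:normal}
D's=0,\qquad D''s+s\wedge s=0,
\end{equation}
and such that all weights of $s$ are positive for some grading of $D''$. Its \emph{order} is the supremum, over all gradings, of the lowest weight of $s$. A morphism of normal pairs is a bundle map intertwining both the operators $D''$ and the forms $s$.
\end{defn}

By \eqref{eq:normal}, a normal pair defines for every $\lambda$ a flat $\lambda$-connection
\[
\cD_\lambda=D''+\lambda D'+s .
\]

\begin{prop}\label{prop:normal}
Fix $\lambda\in\C$.
\begin{enumerate}
\item Every object $(E,\cD)$ of $\sC_\lambda$ equals $\cD_\lambda$ for a unique normal pair on $E$. This defines an isomorphism between $\sC_\lambda$ and the category of normal pairs, compatible with sums, duals and tensor products.
\item A normal pair of rank $N$ has order at least $1/N$, and there is a filtration of $E$ which is a Simpson filtration for all its $\cD_{\lambda'}$, $\lambda'\in\C$.
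\end{enumerate}
\end{prop}

\begin{proof}
\emph{Semistability.} Take a normal pair and a grading making $s$ positive. The sums $E_{\ge w}$ of eigenspaces of $\xi$ are holomorphic for $\cD_0$. Its Higgs field maps $E_{\ge w}$ to $E_{\ge w-1}\otimes K_C$, and the associated graded Higgs bundle is $D''$. An invariant subsheaf of $(E,\cD_0)$ has the same degree as its associated graded, which is an invariant subsheaf of $(E,D'')$. So $\cD_0$ is semistable.

\emph{Morphisms.} A morphism of normal pairs commutes with $D'$ by Lemma \ref{lem:hodge}(a), hence with $\cD_\lambda$. Conversely, take two normal pairs, with gradings making $s_1,s_2$ positive, and let $f$ intertwine their $\lambda$-connections:
\[
D''f+\lambda D'f+s_2f-fs_1=0 .
\]
Applying $D'$ gives
\[
D''D'f+s_2\wedge D'f+D'f\wedge s_1=0 .
\]
If $D'f\ne0$, let $m$ be least with $D'f_m\neq0$. The weight $m+1$ part of this equation is $D''D'f_m=0$, contradicting Lemma \ref{lem:hodge}(a). Hence $D'f=0$, so $D''f=0$ and $s_2f=fs_1$. Taking $f=1$ proves uniqueness of the normal pair. Sums, duals and tensor products of normal pairs are normal pairs, so the compatibilities follow.

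\emph{Existence.} Choose a Simpson filtration $F^\bullet$ of $(E,\cD)$. The socle filtration of $\Gr_FE$ in $\sC_0$ has at most $N$ steps and polystable quotients. It is unchanged when the Higgs field is rescaled, so it consists of graded subbundles. Split both filtrations smoothly:
\[
E=\bigoplus E_{j,k},\qquad 0\le k\le N-1 .
\]
Here $j$ is the index of $F^\bullet$, and the subobjects in the socle filtration are the sums over $k\ge k_0$. Let $D''$ be the direct sum of the polystable quotients.

On each quotient, the circle acting by $e^{ij\theta}$ acts isometrically on the set of harmonic metrics. That set is a symmetric space of nonpositive curvature, so there is a fixed point. Thus some harmonic metric makes the $E_{j,k}$ orthogonal, and $\xi=j+k/N$ is a grading.

Put $s=\cD-D''-\lambda D'$. For the grading by $j$ alone, $s$ has nonnegative integer weights, and its weight zero part raises $k$. The other parts lower $k$ by at most $N-1$. So all weights of $s$ with respect to $\xi$ are at least $1/N$.

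It remains to arrange $D's=0$. Flatness reads $D''s+\lambda D's+s\wedge s=0$, and applying $D'$ gives
\begin{equation}\label{eq:gaugefix}
D'D''s+D's\wedge s-s\wedge D's=0 .
\end{equation}
Let $m$ be least with $D's_m\ne0$. The weight $m+1$ part of \eqref{eq:gaugefix} says that $D's_m$ is $D''$-closed. By Lemma \ref{lem:hodge}(b), $D's_m=D'D''u$ for an endomorphism $u$ of weight $m$, necessarily nilpotent. Conjugating $\cD$ by $1+u$ changes $s$ by $-D''u$ plus terms of weight greater than $m$. After finitely many such steps $D's=0$, and all weights of $s$ are still at least $1/N$. Transporting the pair back by the resulting gauge transformation proves existence, and the bound on the order.

Finally, each $u$ has positive weight and so preserves $F^\bullet$. The $(1,0)$ part of $D'$ preserves $F^\bullet$, and its $(0,1)$ part maps $F^j$ into $F^{j+1}$. Adding a multiple of $D'$ therefore preserves the conditions of Theorem \ref{thm:filtration} and the graded Higgs bundle.
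\end{proof}

\section{The scaling limit, for $G=GL(N,\C)$}

\subsection{The main theorem for $G=GL(N,\C)$}

\begin{thm}\label{thm:main}
Let $(E,\dbar_E,\varphi)$ be any polystable Higgs bundle of rank $N$ and degree zero. Write $\dbar_E+\varphi=D''+s$, where $(D'',s)$ is its normal pair, and let $D'=\partial_0+\varphi_0^\dagger$. Fix $\hbar\in\C^\times$.
\begin{enumerate}
\item As $R\to0$, the connections $\nabla_{R,\hbar}$ converge in $C^\infty$ to the flat connection
\begin{equation}\label{eq:limit}
\nabla_{0,\hbar}=\hbar^{-1}\varphi+\dbar_E+\partial_0+\hbar\,\varphi_0^\dagger .
\end{equation}
Some Simpson filtration of the Higgs bundle makes $\nabla_{0,\hbar}$ a partial oper.
\item There is an integer $n\ge1$ such that, in each $C^k$ norm and for small $R$, $\nabla_{R,\hbar}$ is a convergent power series in $R^{2/n}$. If $s=0$ it is independent of $R$. Otherwise the order $a$ of $(D'',s)$ is a rational number, $a\geq 1/N$, and
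\[
\nabla_{R,\hbar}-\nabla_{0,\hbar}=R^{2a}\big(B_\hbar+o(1)\big)\quad\text{with }B_\hbar\ne0 .
\]
\item The assignment $(E,\dbar_E,\varphi)\mapsto(E,\nabla_{0,\hbar})$, acting as the identity on bundle maps, is a tensor equivalence from polystable Higgs bundles of degree zero to completely reducible flat bundles. Stable Higgs bundles correspond to irreducible connections. In particular it is a bijection $\cM_{\mathrm{Dol}}\to\cM_{\mathrm{dR}}$ of moduli spaces.
\end{enumerate}
\end{thm}

\begin{ex}
In the notation of \cite{DFKMMN}, a point $\varphi_{\mathbf u}$ of the Hitchin component, with $\mathbf u=(\phi_2,\dots,\phi_N)$, has $D''=\dbar_E+\varphi_{\mathbf 0}$ and $s=\varphi_{\mathbf u}-\varphi_{\mathbf 0}$. Indeed $D's=0$ because $[X_+,X_n]=0$. The grading is unique up to adding a constant, and $\phi_k$ has weight $k$. So \eqref{eq:limit} is the oper found in \cite{DFKMMN}. The error has exact order $R^{2k}$, where $k$ is least with $\phi_k\ne0$.
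\end{ex}

\subsection{A finite-dimensional model}

We need two facts about a representation of a complex reductive group, possibly disconnected.
\begin{itemize}
\item (Kempf \cite[Theorem 1.4]{Kempf}.) If the closure of the orbit of $v$ meets a closed invariant subvariety $Y$, then $\lim_{\tau\to0}\gamma(\tau)v\in Y$ for some cocharacter $\gamma$.
\item (Kempf--Ness \cite{KN}.) Fix a Hermitian norm invariant under a maximal compact subgroup. If $v$ has least norm in its orbit, then its stabilizer is the complexification of its stabilizer in that subgroup.
\end{itemize}

Let $\hat K$ be a compact Lie group with a surjective character $\nu:\hat K\to U(1)$, and let $K=\ker\nu$. Let $\hat H$ and $H$ be their complexifications, and let $V$ be a finite-dimensional representation of $\hat H$.

A \emph{potential} is a germ at the origin of a real analytic function $\Psi:\C\times V\to\R$ such that
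\[
\Psi(\nu(k)t,kx)=\Psi(t,x)\qquad(k\in\hat K),
\]
and such that the Levi form of $\Psi(0,\cdot)$ at $0$ is positive definite. We use this form as the Hermitian norm on $V$. A point $(t,x)$ is \emph{balanced} if the differential of $\Psi(t,\cdot)$ at $x$ vanishes on $\fh x$.

A cocharacter $\gamma:\C^\times\to\hat H$ has \emph{degree} $n$ if $\nu(\gamma(\tau))=\tau^n$. It is \emph{unitary} if $\gamma(U(1))\subset\hat K$. It \emph{contracts $v$ at rate $a>0$} if $n>0$ and $\gamma(\tau)v=O(|\tau|^{na})$ as $\tau\to0$.

\begin{prop}\label{prop:finite}
Let $\Psi$ be a potential. Suppose that $v\in V$ has closed $H$-orbit, and that some cocharacter contracts $v$ at rate $a>0$. Then there exist $v'\in Hv$, a unitary cocharacter $\gamma$ of degree $n>0$ contracting $v'$ at rate $a$, and a real analytic germ $g:(\C,0)\to(H,1)$, such that
\begin{equation}\label{eq:equivariant}
g(e^{i\theta}\tau)=\gamma(e^{i\theta})\,g(\tau)\,\gamma(e^{i\theta})^{-1}
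\end{equation}
and $(\tau^n,g(\tau)\gamma(\tau)v')$ is balanced for all small $\tau\ne0$.
\end{prop}

\begin{proof}
We use induction on $(\dim K,|\pi_0K|)$, ordered lexicographically. This pair decreases on passing to a proper closed subgroup.

\emph{Step 1: removing invariant vectors.} Write $V=V^H\oplus V^\perp$ and $v=v^H+v^\perp$. The group $\hat H/H\cong\C^\times$ acts on $V^H$. By hypothesis $t\cdot v^H$ is a polynomial in $t$ which is $O(|t|^a)$. So $\Psi(t,t\cdot v^H+x)$ is a potential on $V^\perp$, and it suffices to prove the proposition for this potential and $v^\perp$.

We may therefore assume $V^H=0$. If $v=0$, take $g=1$ and any unitary cocharacter of positive degree. This covers the case of trivial $K$. From now on $v\ne0$.

\emph{Step 2: the leading term of $v$.} Choose generators $f_j$ of $\C[V]^H$, homogeneous of degrees $d_j>0$, with $f_j(gx)=\nu(g)^{w_j}f_j(x)$ for $g\in\hat H$. Since $Hv$ is closed and nonzero, some $f_j(v)\ne0$. Put
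\[
b=\min\{w_j/d_j: f_j(v)\ne0\}.
\]
Evaluating the $f_j$ along the given cocharacter shows that $b\ge a$. Write $b=\ell/q$ with positive integers $\ell,q$. Define
\[
\hat H'=\{(g,z)\in\hat H\times\C^\times:\nu(g)=z^q\},\qquad \nu'(g,z)=z,\qquad (g,z)*x=z^{-\ell}gx .
\]
Then $\ker\nu'=H$, and $\hat K'=\hat H'\cap(\hat K\times U(1))$ is a compact form acting unitarily on $V$.

We have $f_j((g,z)*v)=z^{qw_j-\ell d_j}f_j(v)$. So as $z\to0$, the image of $(g,z)*v$ in $V\git H$ tends to a point $y$ which is fixed by $\hat H'$ and is not the image of $0$. Let $O$ be the closed $H$-orbit over $y$. It is $\hat H'$-invariant.

Let $\hat H'$ act on $V\times\C$ by $*$ and $\nu'$. The closure of the orbit of $(v,1)$ has closed image in $(V\git H)\times\C$. This image contains $(y,0)$, so the closure contains $O\times\{0\}$. By Kempf's theorem there is a cocharacter $\gamma_1$ of $\hat H'$, of positive degree, with
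\[
\lim_{\tau\to0}\gamma_1(\tau)*v=v_1\in O .
\]
After translating $v$ and conjugating $\gamma_1$ by an element of $H$, we may assume that $v_1$ has least norm in $O$.

Let $\hat H_1\subset\hat H'$ be the stabilizer of $v_1$. It contains $\gamma_1$, and it is the complexification of $\hat K_1=\hat H_1\cap\hat K'$. In particular $\nu'(\hat K_1)=U(1)$. Let $H_1$ and $K_1$ be the kernels of $\nu'$ on these groups. Since $v_1\ne0$ and $V^H=0$, we have $K_1\ne K$. The subspace $V_1=(\fh v_1)^\perp$ is $\hat H_1$-invariant.

\emph{Step 3: moving $v$ into $v_1+V_1$.} Grade $V=\fh v_1\oplus V_1$ and $\fh$ by the weights of $\gamma_1$. Then $v-v_1$ has positive weights. Suppose that the lowest term of its $\fh v_1$-component is $\eta v_1$, with $\eta$ of weight $m>0$. Replacing $v$ by $e^{-\eta}v$ removes this term, and otherwise changes only terms of weight greater than $m$. After finitely many steps,
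\[
v=v_1+w,\qquad w\in V_1\text{ with positive weights}.
\]
So $\gamma_1$ contracts $w$ at some positive rate.

We claim that $H_1w$ is closed. Suppose $\eta\in\fh$ annihilates $v$. Write $\eta=\eta_1+\eta_2$, with $\eta_1\in\fh_1$ and $\eta_2$ in an $\hat H_1$-invariant complement. As $\eta_1v=\eta_1w\in V_1$, the $\fh v_1$-component of $\eta_2(v_1+w)$ vanishes. Hence the lowest weight term of $\eta_2$ annihilates $v_1$, which forces $\eta_2=0$. Thus the stabilizers satisfy $\dim H_v=\dim(H_1)_w$.

If $w''\in\overline{H_1w}$, then $v_1+w''\in\overline{Hv}=Hv$, and so
\[
\dim(H_1)_{w''}\le\dim H_{v_1+w''}=\dim(H_1)_w .
\]
Boundary points of an orbit have stabilizers of strictly larger dimension. This proves the claim.

\emph{Step 4: rescaling the potential.} Expand $\Psi$ in $t,\bar t,x,\bar x$. The sum of the monomials not involving $\bar x$ is $K$-invariant and holomorphic in $x$, so its differential vanishes on $\fh x$. The same holds for the monomials not involving $x$. Discarding both kinds changes neither the balanced points nor the Levi form.

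Every remaining monomial involves both $x$ and $\bar x$. Therefore
\[
\Psi'(z,x)=|z|^{-2\ell}\,\Psi(z^q,z^\ell x)
\]
is real analytic near $\{0\}\times V$, and $\Psi'(0,x)=|x|^2$. It is $\hat K'$-invariant. For $z\neq0$, the point $(z,x)$ is balanced for $\Psi'$ exactly when $(z^q,z^\ell x)$ is balanced for $\Psi$.

\emph{Step 5: a potential on $V_1$.} Let $\fm$ be a $\hat K_1$-invariant complement of $i\fk_1$ in $i\fk$. For $x\in V_1$ and $u\in\fm$ put
\[
F(z,x,u)=\Psi'\big(z,e^u(v_1+x)\big).
\]
The function $F(0,0,u)=|e^uv_1|^2$ has a critical point at $u=0$, with positive definite Hessian $4|uv_1|^2$. The implicit function theorem gives a real analytic, $\hat K_1$-equivariant family of critical points $u(z,x)$ with $u(0,0)=0$. Set $\Psi_1(z,x)=F(z,x,u(z,x))$.

Since $x\perp\fh v_1$, the $u$-derivative of $F$ at $(0,x,0)$ is $O(|x|^2)$. So $u(0,x)=O(|x|^2)$ and
\[
\Psi_1(0,x)=|v_1|^2+|x|^2+O(|x|^4).
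\]
Thus $\Psi_1$ is a potential for $(\hat K_1,\nu',V_1)$.

Suppose that $(z,x)$ is small and balanced for $\Psi_1$, and write $u=u(z,x)$. Consider the differential of $\Psi'(z,\cdot)$ at $e^u(v_1+x)$ as a real linear form on $\fh$. It vanishes on $\fk$ by invariance. Taking components in $i\fk$, it also vanishes on
\[
\frac{\sinh\ad u}{\ad u}\,\fm\qquad\text{and}\qquad\cosh(\ad u)\,i\fk_1 .
\]
The first holds because $u$ is critical. The second holds because $u$ is critical, $(z,x)$ is balanced, and $H_1$ fixes $v_1$. For small $u$ these three subspaces span $\fh$. So $(z,e^u(v_1+x))$ is balanced for $\Psi'$.

\emph{Step 6: conclusion.} Apply the inductive hypothesis to $\Psi_1$ and $w$. It gives $w'\in H_1w$, a unitary cocharacter $\gamma'$ of $\hat H_1$ of degree $n'$, and a germ $g_1$. Let $\gamma$ be the projection of $\gamma'$ to $\hat H$; it has degree $n=qn'$. Put
\[
v'=v_1+w',\qquad x(\tau)=g_1(\tau)\big(\gamma'(\tau)*w'\big),\qquad g(\tau)=e^{u(\tau^{n'},x(\tau))}g_1(\tau).
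\]
Then $v'\in Hv$, and $g$ is real analytic with $g(0)=1$ and satisfies \eqref{eq:equivariant}. With $z=\tau^{n'}$ we have
\[
\gamma(\tau)v'=z^\ell\big(v_1+\gamma'(\tau)*w'\big)=O(|\tau|^{nb}),\qquad
g(\tau)\gamma(\tau)v'=z^\ell e^{u(z,x(\tau))}\big(v_1+x(\tau)\big).
\]
The first formula shows that $\gamma$ contracts $v'$ at rate $b\ge a$. The second, with Steps 4 and 5, gives the balancing condition.
\end{proof}

\subsection{Proof of the main theorem for $G=GL(N,\C)$}\label{sec:proof}

The connection \eqref{eq:limit} corresponds to the $\hbar$-connection $\cD_\hbar$. So part (3), and the statement about partial opers, follow from Proposition \ref{prop:normal}. It remains to compare $D'(R)$, defined in \eqref{eq:DR}, with $D'$. If $s=0$, then $(R^\xi)^*h_0$ is harmonic for $\dbar_0+R\varphi_0$ and $D'(R)=D'$. Assume $s\ne0$.

Fix any grading $\xi$ for which the lowest weight $a_0$ of $s$ is positive. Fix a harmonic metric $h_0$ of $D''$ making $\xi$ self-adjoint. Adjoints, $\mu$ and $M$ are taken with respect to $h_0$.

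\medskip\noindent\emph{Step 1: a finite-dimensional representation.}
Let pairs $(g,z)$, with $g$ a gauge transformation and $z\in\C^\times$, act on $0$-connections by
\[
\dbar_E+\varphi\mapsto g(\dbar_E+z\varphi)g^{-1}.
\]
Let $\hat H$ be the stabilizer of $D''$, and put $\nu(g,z)=z$. Then $H=\ker\nu=A^\times$. If $n\xi$ has integer eigenvalues, then $\gamma_\xi(\tau)=(\tau^{n\xi},\tau^n)$ is a cocharacter of $\hat H$ of degree $n$, acting on forms by $\tau^{n\sW}$. So $\hat H=H\gamma_\xi(\C^\times)$ is the complexification of the compact group $\hat K$ of its elements with $g$ unitary and $|z|=1$. Conversely, every unitary cocharacter of positive degree comes from a grading in this way.

The space
\[
V=\sum_m A\,s_m\,A\subset\Omega^1(\End E)
\]
is finite-dimensional and $\hat H$-invariant. It contains $s$ and is annihilated by $D'$. The cocharacter $\gamma_\xi$ contracts $s$ at rate $a_0$.

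\medskip\noindent\emph{Step 2: the orbit $Hs$ is closed.}
By Kempf's theorem, it suffices to show that any limit $s'=\lim_{t\to0}\eta(t)s\eta(t)^{-1}$ along a cocharacter $\eta$ of $H$ lies in $Hs$. Write $\eta(t)=\sum t^j\pi_j$ with projectors $\pi_j\in A$, and let $E^{\ge j}$ be the image of $\sum_{i\ge j}\pi_i$. Then $s$ preserves each $E^{\ge j}$, and $s'=\sum\pi_js\pi_j$.

The $E^{\ge j}$ are degree zero Higgs subbundles of the polystable Higgs bundle $D''+s$. So this filtration is split by projectors $\pi_j'$ which commute with $D''+s$. By Proposition \ref{prop:normal}, the $\pi_j'$ lie in $A$ and commute with $s$. The unipotent element $g=\sum\pi_j\pi_j'$ of $H$ then satisfies $gs=s'g$, as required.

\medskip\noindent\emph{Step 3: a potential on $V$.}
For $x\in V$ and a gauge transformation $g$, put
\[
F(x,g)=\|x\|^2+M(D''+x,g).
\]
For self-adjoint $\eta\in A$, integrating \eqref{eq:moment} gives $\IP{\mu(D''+x),\eta}=\IP{[\eta,x],x}$. By \eqref{eq:donaldson} it follows that $M(D''+x,g_0)=\|g_0xg_0^{-1}\|^2-\|x\|^2$ for $g_0\in H$. Hence
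\begin{equation}\label{eq:F}
F(x,gg_0)=F(g_0xg_0^{-1},g)\qquad(g_0\in H).
\end{equation}

Let $\fm$ be the space of self-adjoint sections of $\End E$ orthogonal to $A$, and let $\Pi$ be the orthogonal projection onto $A^\perp$. By \eqref{eq:donaldson}, $u\in\fm$ is a critical point of $F(x,e^u)$ on $\fm$ exactly when
\begin{equation}\label{eq:reduced}
\Pi\,\frac{\sinh\ad u}{\ad u}\,\mu\big(e^u\cdot(D''+x)\big)=0 .
\end{equation}
Here, by \eqref{eq:partner},
\begin{equation}\label{eq:mu}
\mu\big(e^u\cdot(D''+x)\big)=i\Lambda\big[e^{-u}(D'+x^\star)e^u,\;e^u(D''+x)e^{-u}\big].
\end{equation}
The linearization of \eqref{eq:reduced} in $u$ at $x=u=0$ is $2(D'')^*D''$. On $\fm$ this is an isomorphism from $C^{k+2,\alpha}$ to $C^{k,\alpha}$. The analytic implicit function theorem gives a $\hat K$-equivariant solution $u(x)$ with $u(0)=0$, real analytic near $0$ in each H\"older space.

The equation extends holomorphically if we treat $x$ and $x^\star$ as independent and allow $u$ to be any section in $A^\perp$. When $x^\star=0$ and $u=0$, the expression \eqref{eq:mu} equals $i\Lambda D'x=0$. By uniqueness, $u$ vanishes when $x^\star=0$. Since $u$ is self-adjoint on the real locus, we conclude:
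\begin{equation}\label{eq:mixed}
\text{every monomial in the Taylor series of $u(x)$ involves both $x$ and $\bar x$.}
\end{equation}
In particular $u(x)=O(\|x\|^2)$, and likewise $\mu(D''+x)=O(\|x\|^2)$. So
\[
\Psi(x)=F(x,e^{u(x)})=\|x\|^2+O(\|x\|^4)
\]
is a potential, independent of $t$.

Suppose that $x$ is small and balanced, and write $u=u(x)$ and $\mu=\mu(e^u\cdot(D''+x))$. For self-adjoint $\eta\in A$, the criticality of $u$ and \eqref{eq:F} give
\[
0=\frac{d}{dt}\Big|_{t=0}\Psi(e^{t\eta}xe^{-t\eta})=\frac{d}{dt}\Big|_{t=0}F(x,e^ue^{t\eta})=2\IP{\mu,\cosh(\ad u)\eta}.
\]
Together with \eqref{eq:reduced}, this makes $\mu$ orthogonal to the image of
\[
b+\eta\mapsto\frac{\sinh\ad u}{\ad u}\,b+\cosh(\ad u)\eta\qquad(b\in\fm).
\]
This operator on self-adjoint sections is close to the identity in $L^2$. Hence $\mu=0$.

\medskip\noindent\emph{Step 4: the harmonic metrics.}
Apply Proposition \ref{prop:finite} to $\Psi$ and $s$. Conjugating the Higgs bundle by an element of $H$ fixes $D''$ and $D'$, conjugates $D'(R)$, and does not change the order. So we may assume that the point $v'$ it provides is $s$ itself. Replace $\xi$ by the grading of the new cocharacter $\gamma$, which has degree $n$. Let $a_1\ge a_0$ be the lowest weight of $s$ in this grading. Set
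\[
x(\tau)=g(\tau)\big(\tau^{n\sW}s\big)g(\tau)^{-1},\qquad u=u(x(\tau)).
\]
For small $\tau>0$ put $R=\tau^n$ and $\kappa=e^ug(\tau)R^\xi$. Then
\[
\kappa\cdot(\dbar_E+R\varphi)=e^u\cdot(D''+x(\tau)),
\]
and $\mu$ vanishes on this by Step 3. So we may take $h(R)=\kappa^*h_0$; it is smooth by elliptic regularity. Since $g(\tau)$ commutes with $D'$, \eqref{eq:partner} gives
\[
\partial_E^{h(R)}+R\varphi^{\dagger_{h(R)}}=R^{-\xi}\big(D'+B(\tau)\big)R^\xi,
\]
where
\[
B(\tau)=g(\tau)^{-1}\,y(x(\tau))\,g(\tau),\qquad y(x)=e^{-2u(x)}D'(e^{2u(x)})+e^{-2u(x)}x^\star e^{2u(x)} .
\]
Multiplying the $(0,1)$ part by $R$, we obtain
\begin{equation}\label{eq:difference}
D'(R)=D'+R^{1-\sW}B(\tau).
\end{equation}

\medskip\noindent\emph{Step 5: the expansion.}
The form $B(\tau)$ is defined and real analytic for all small complex $\tau$. Write
\[
B(\tau)=\sum_{j,k\ge0}B_{jk}\,\tau^j\bar\tau^k .
\]
By \eqref{eq:equivariant}, $x(e^{i\theta}\tau)=e^{in\theta\sW}x(\tau)$. The map $\star$ is conjugate-linear and sends weight $m$ to weight $1-m$. Also $u$ is equivariant, and $D'$ has weight $1$. Therefore
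\[
B(e^{i\theta}\tau)=e^{in\theta(\sW-1)}B(\tau),
\]
which says that $B_{jk}$ has weight $1+(j-k)/n$. For $\tau>0$, \eqref{eq:difference} becomes
\begin{equation}\label{eq:series}
D'(R)-D'=\sum_{j,k\geq0}B_{jk}\,\tau^{2k}=\sum_{k\ge0}\Big(\sum_jB_{jk}\Big)R^{2k/n}.
\end{equation}
Since only finitely many weights occur, $|j-k|$ is bounded on the nonzero terms. So in each H\"older norm the series converges for small $R$.

By \eqref{eq:mixed}, every monomial of $y(x)$ involves $\bar x$, and $y(x)=x^\star+O(\|x\|^2)$. Moreover $x(\tau)$ is $\tau^{na_1}$ times a real analytic function whose value at $0$ is $s_{a_1}$. Hence
\[
B_{jk}=0\ \text{ for }k<na_1,\qquad B_{0,na_1}=s_{a_1}^\star\ne0 .
\]
For fixed $k$ the $B_{jk}$ have distinct weights, so they cannot cancel. Thus \eqref{eq:series} begins with a nonzero multiple of $R^{2a_1}$.

In particular $a_1$ does not depend on the grading chosen at the start. It is at least $a_0$ for every such choice, and it is attained by a grading, so it equals the order $a$. Finally,
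\[
\nabla_{R,\hbar}-\nabla_{0,\hbar}=(D'(R)-D')^{1,0}+\hbar\,(D'(R)-D')^{0,1}.
\]
This proves (1) and (2). \qed

\subsection{The slowest convergence}

\begin{ex}\label{ex:sharp}
Let $N\ge2$, and let $D''=\dbar$ on the trivial bundle of rank $N$, so that $D'=\partial$. In terms of matrix units put
\[
X=\sum_{i<N}e_{i,i+1},\qquad Y=e_{N,1}.
\]
As the genus is at least $2$, there are nonzero holomorphic $1$-forms $\alpha,\psi_0$ with $\int\bar\alpha\wedge\psi_0=0$. Define $\partial$-exact $(1,0)$-forms $\psi_1,\psi_2,\dots$ by $\dbar\psi_{k+1}=-\bar\alpha\wedge\psi_k$. This is possible because the right side has integral zero, by Stokes' theorem when $k\ge1$. The finite sum
\[
s=\bar\alpha\,X+\sum_{k\ge0}\psi_k\,(\ad X)^kY
\]
satisfies \eqref{eq:normal}. Its weights are at least $1/N$ for $\xi=-\frac1N\operatorname{diag}(1,\dots,N)$. So $(D'',s)$ is a normal pair, and the harmonic part of $s$ is $\bar\alpha X+\psi_0Y$.

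By Proposition \ref{prop:normal}, a subobject of $D''+s$ in $\sC_0$ is a constant subspace preserved by $s$, hence by $X$ and $Y$. It is therefore zero or everything, and $D''+s$ is a stable $SL(N,\C)$-Higgs bundle.

Any grading $\xi'$ is a constant matrix. If $s$ has weights at least $b$ for $\xi'$, then $X$ has $\ad\xi'$-weights at least $b$, and $Y$ has $\ad\xi'$-weights at least $b-1$. Since $\Tr(X^{N-1}Y)=1$, we get $Nb-1\le0$. So the order is $1/N$, and the error in Theorem \ref{thm:main} has exact order $R^{2/N}$.
\end{ex}

\subsection{Attracting sets}

Let $\cM_{\mathrm{Hod}}\to\C$ be Simpson's moduli space of semistable flat $\lambda$-connections of rank $N$ and degree zero \cite{S97}. It is a good quotient, by a reductive group, of a scheme parameterizing framed objects. It carries the linearized action $t\cdot\cD=\cD^{0,1}+t\cD^{1,0}$ of $\C^\times$ \cite{S10}. For a fixed point $p$, let $W(p)$ be the reduced variety of points which tend to $p$ as $t\to0$, and let $W^\lambda(p)$ be its fibre over $\lambda$.

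For a normal pair, $t\cdot\cD_\lambda$ is gauge equivalent to $D''+t\lambda D'+t^{\sW}s$. So $[\cD_\lambda]\in W(p)$ exactly when $p=[D'']$, and the conformal limit maps $W^0(p)$ bijectively to $W^\hbar(p)$.

\begin{prop}\label{prop:attract}
For every fixed point $p$, the conformal limit $W^0(p)\to W^\hbar(p)$ is an isomorphism of algebraic varieties.
\end{prop}

\begin{proof}
We follow the method of Simpson's local triviality theorem \cite[\S10]{S94}, \cite[\S9]{S97}. Represent $p$ by a polystable $D''$, with groups $H\subset\hat H$ as in \S\ref{sec:proof}. For a local Artin $\C$-algebra with maximal ideal $\mathfrak n$, consider the solutions $s\in\Omega^1(\End E)\otimes\mathfrak n$ of \eqref{eq:normal}. Such a solution satisfies
\[
s=s_{\mathrm{harm}}-(D'')^*\mathsf G(s\wedge s),
\]
where $\mathsf G$ is the Green operator, so it is determined by its harmonic part. The solutions thus form a closed formal subscheme $\cS$ of the space of harmonic $1$-forms, with the same tangent space. The group $\hat H$ acts on $\cS$.

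The equivariant family $D''+\lambda D'+s$ over $\cS\times\operatorname{Spf}\C[[\lambda]]$ is a miniversal deformation of $D''$. Indeed, it induces a bijection on first order deformations. For versality, suppose that a deformation satisfies $D's=0$ modulo an ideal $I$ with $I\mathfrak n=0$. Then \eqref{eq:gaugefix} gives $D''D's=0$. So $D's=D'D''u$ with $u\in\Omega^0(\End E)\otimes I$, and conjugation by $1+u$ achieves $D's=0$.

By Luna's slice theorem \cite{Luna,AHR}, the completed local ring of a good quotient at a closed orbit is the ring of stabilizer invariants of an equivariant miniversal deformation. We obtain $\C^\times$-equivariant isomorphisms
\begin{equation}\label{eq:local}
\widehat\cO_{\cM_{\mathrm{Hod}},p}\cong\cO(\cS)^H[[\lambda]]\cong\widehat\cO_{\cM_{\mathrm{Dol}}\times\C,(p,0)} .
\end{equation}

In an invariant affine neighbourhood of a fixed point, the attracting set is cut out by the homogeneous functions of weight $\le0$ which vanish at the point. It is a positively graded affine cone, so it is determined by the completed local ring with its action. Hence \eqref{eq:local} gives an equivariant isomorphism $W^0(p)\times\C\to W(p)$ over $\C$.

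For a normal pair $(D'',s)$ and $\lambda\in\C$, the map $\tau\mapsto(\tau^{n\sW}s,\tau^n\lambda)$ is a formal arc in $\cS\times\operatorname{Spf}\C[[\lambda]]$. So this isomorphism carries the curve $\tau^n\cdot([\cD_0],\lambda)$ to the curve $\tau^n\cdot[\cD_\lambda]$ to all orders at $\tau=0$, and therefore identically. Taking $\tau=1$ and $\lambda=\hbar$ finishes the proof.
\end{proof}

\section{The scaling limit, for reductive $G$}\label{sec:G}

\subsection{The main theorem for general $G$}

Let $G$ be a connected complex reductive group, and let $P$ be a smooth principal $G$-bundle on $C$. For a representation $\rho$ of $G$, write $E_\rho$ for the associated vector bundle. We call a Higgs structure $(\dbar_P,\varphi)$ on $P$ \emph{polystable} if every $E_\rho$ is polystable of degree zero. We call a flat connection on $P$ \emph{completely reducible} if every $E_\rho$ is completely reducible. For semisimple $G$ these are the usual notions.

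In the polystable case, $(\dbar_P,R\varphi)$ has a harmonic reduction to a maximal compact subgroup, and this induces harmonic metrics on all the $E_\rho$ \cite[\S6]{S92}. Formula \eqref{eq:family} then defines flat connections $\nabla_{R,\hbar}$ on $P$, inducing the connections \eqref{eq:family} on the $E_\rho$.

\begin{thm}\label{thm:G}
Fix $\hbar\in\C^\times$. For every polystable Higgs structure on $P$, the connections $\nabla_{R,\hbar}$ converge in $C^\infty$ as $R\to0$, with a convergent expansion in a fractional power of $R$. The error is $O(R^{2/N})$ if $G$ has a representation of dimension $N$ with finite kernel.

The limit defines a gauge equivariant bijection from polystable Higgs structures on $P$ to completely reducible flat connections on $P$. In particular it gives a bijection $\cM_{\mathrm{Dol}}(G)\to\cM_{\mathrm{dR}}(G)$ which preserves automorphism groups.
\end{thm}

\begin{proof}
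If $\rho$ has finite kernel, the connections on $P$ form a closed affine subspace of the connections on $E_\rho$. So the statements about convergence follow from Theorem \ref{thm:main}. The limit induces the conformal limit on every $E_\rho$. It is therefore completely reducible, and it determines the Higgs structure. Gauge equivariance is clear from \eqref{eq:family}.

Conversely, let $\nabla$ be a completely reducible flat connection on $P$. By Theorem \ref{thm:main}(3), each $(E_\rho,\nabla)$ is the conformal limit of a unique polystable Higgs structure $\cD^\rho$ on $E_\rho$. These structures are natural in $\rho$ and compatible with tensor products. Subtracting the operators induced by a fixed $\dbar$-operator on $P$ leaves forms $\theta_\rho\in\Omega^1(\End E_\rho)$, natural in $\rho$, with
\[
\theta_{\rho\otimes\rho'}=\theta_\rho\otimes1+1\otimes\theta_{\rho'} .
\]
By Tannaka duality they come from a single form in $\Omega^1(\ad P)$. So the $\cD^\rho$ are induced by a polystable Higgs structure on $P$, and its conformal limit is $\nabla$.
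\end{proof}

\subsection{Bases of higher dimension}

\begin{thm}
Theorems \ref{thm:main} and \ref{thm:G} remain true if $C$ is replaced by a smooth connected complex projective variety with a K\"ahler form in an ample class, and ``degree zero'' is replaced by ``vanishing rational Chern classes''.
\end{thm}

\begin{proof}
For such Higgs bundles, polystability is again equivalent to the existence of a metric with $\mu=0$. Such a metric satisfies $(D')^2=[D',D'']=0$, Lemma \ref{lem:hodge} holds, and $\sC_0$ is abelian \cite[\S\S1--3]{S92}.

By \cite[Theorem 5.5]{Langer}, every object of $\sC_\lambda$ has a Griffiths transverse filtration whose associated graded is torsion free and slope semistable. This graded sheaf has vanishing rational Chern classes, and hence the Hilbert polynomial of a trivial bundle. By \cite[Theorem 2]{S92} it is locally free, and is an iterated extension of stable Higgs bundles with vanishing Chern classes. So Theorem \ref{thm:filtration} holds.

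The proofs of Proposition \ref{prop:normal} and of Theorems \ref{thm:main} and \ref{thm:G} use only these facts and the K\"ahler identities, and they apply without change.
\end{proof}

\end{document}
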